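\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}{Remark}[section]
\newtheorem*{PropA}{Proposition A}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bv}{\mathbf{v}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title[Blow-up surface for semilinear damped wave equations]{
The blow-up surface and the exact blow-up rate for the wave equation
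with a time-dependent damping and the nonlinearity $|u|^p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the blow-up of solutions to $\Box u+b(t)u_t=|u|^p$
in every space dimension $n$, for $1<p<1+4/(n-1)$
and for arbitrary data of locally finite energy.
If a solution is not global, then its whole blow-up surface
is a spacelike $C^1$ hypersurface.
In particular, there are no characteristic points.
At every point of this surface the solution is asymptotic to a Lorentz transform
of the ODE solution, and the surface depends continuously on the data.
The undamped equation is included.
The proof rests on a one-sided {\L}ojasiewicz inequality on the hyperbolic space.
\end{abstract}

\maketitle

\section{Introduction}
This paper is concerned with the blow-up of solutions to
\begin{align}\label{eq}
\begin{cases}
\Box u+b(t)u_t=|u|^p, &\quad t>0,\ x\in\R^n,\\
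u(0)=u_0,\quad u_t(0)=u_1, &\quad x\in\R^n.
\end{cases}
\end{align}
The unknown $u$ is real-valued, $\Box=\partial_t^2-\Delta$,
and $b$ is any smooth real function on $[0,\infty)$.
The linear part is the telegraph equation if $b\equiv1$
and the wave equation if $b\equiv0$.

A great deal is known about \emph{when} solutions blow up.
For $b\equiv 1$, arbitrarily small data can produce blow-up if $p\le p_F=1+2/n$
(Li and Zhou \cite{LiZh}, Todorova and Yordanov \cite{ToYo}, Zhang \cite{Zh}).
For $b\equiv0$ and for integrable $b\ge0$, this happens
below the Strauss exponent $p_S(n)$,
the positive root of $(n-1)p^2-(n+1)p-2=0$ (see \cite{Jo,Si,LaTa}).
For $b(t)\sim(1+t)^{-\beta}$ with $-1\le\beta<1$ and $p<p_F$,
Fujiwara, Ikeda and Wakasugi \cite{FIW} determined the order of the lifespan $T_0$.
The case $p=p_F$ was treated in \cite{LaZh,IkIn}.
All these exponents lie in the subconformal range
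\begin{align}\label{p}
1<p<1+\frac4{n-1}\qquad(1<p<\infty\ \text{ if } n=1),
\end{align}
which we assume throughout.

Our subject is \emph{how} solutions blow up.
This question is also taken up in \cite{FIW},
where a weighted average of the solution is bounded from below by
\begin{align}\label{fiw}
c\Big(1-c'\int_0^t b(s)^{-1}ds\Big)^{-\frac2{p-1}}.
\end{align}
The exponent is that of the ODE $u''=u^p$.
However, the time at which \eqref{fiw} diverges is only an upper bound of $T_0$,
so \eqref{fiw} does not determine the behavior at the singularity.

By the finite speed of propagation, a solution is naturally defined
below a $1$-Lipschitz graph $t=T(x)$, the blow-up surface.
For $b\equiv0$ and $n\le3$, Caffarelli and Friedman \cite{CF86} proved
that this surface is spacelike and of class $C^1$,
under restrictive conditions on the data (see also \cite{CF85} for $n=1$).
Their method uses the positivity of the fundamental solution.

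Later work has mostly dealt with the nonlinearity $|u|^{p-1}u$.
Using the Lyapunov functional of Antonini and Merle \cite{AnMe},
Merle and Zaag \cite{MZ03,MZ05} obtained the order of the blow-up rate
at non-characteristic points under \eqref{p}.
Hamza and Zaag \cite{HaZa} allowed lower order terms such as a damping.
For $n=1$, Merle and Zaag \cite{MZ07,MZ08,MZ12} found the profiles
and the regularity of the blow-up curve.
They showed that characteristic points do occur, but not for nonnegative solutions.
For $n\ge2$, they proved that the set of non-characteristic points
\emph{at which the profile is a Lorentz transform of the ODE solution}
is open and stable, and that $T$ is $C^1$ on it \cite{MZ15,MZ16}.
They also constructed a nearly pyramidal blow-up surface \cite{MZ18}.
Perturbations of ODE blow-up and solutions with a prescribed spacelike
blow-up surface are studied in \cite{DoSc,CMZ,KaLi},
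and \cite{Za} is a recent survey.
To our knowledge, the literature contains no description of the whole
blow-up surface for general data when $n\ge2$,
even for nonnegative solutions of the undamped equation.

We give such a description for \eqref{eq} in all dimensions,
with no condition on the sign, size or symmetry of the data.
We begin with the notion of solution.
For $X=(t_X,x_X)$ with $t_X>0$, let
$\cC(X)=\{(t,x)\,;\,0\le t<t_X-|x-x_X|\}$.

\begin{Definition}
Let $D\subset[0,\infty)\times\R^n$ be a union of cones $\cC(X)$.
A function $u$ is a solution of \eqref{eq} on $D$ if
$\varphi u\in C([0,\infty);H^1)\cap C^1([0,\infty);L^2)$
for every smooth $\varphi$ with compact support in $D$,
the equation holds in the sense of distributions,
and the initial conditions hold on $D\cap\{t=0\}$.
\end{Definition}

Let $(u_0,u_1)\in H^1_{\loc}\times L^2_{\loc}$.
From now on $D$ is the union of all cones $\cC(X)$ which carry a solution.
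By the local theory in the appendix, there is a unique solution $u$ on $D$, and
\[
D=\{(t,x)\,;\,0\le t<T(x)\},
\]
where either $T\equiv\infty$, or $T$ is positive and $1$-Lipschitz.

\begin{Definition}
If $T\not\equiv\infty$, the graph $\Gamma=\{(T(x),x)\}$ is the blow-up surface.
A point $x_0$ is non-characteristic if
$T(x)\ge T(x_0)-\delta|x-x_0|$ near $x_0$ for some $\delta<1$.
For data in $H^1\times L^2$, the lifespan $T_0$ is the supremum of those $t_1$
for which \eqref{eq} has a solution in $C([0,t_1);H^1)\cap C^1([0,t_1);L^2)$.
\end{Definition}

We put
\[
a=\frac2{p-1},\qquad \kappa=\big(a(a+1)\big)^{a/2},\qquad
u_{X,\lambda}(Z)=\lambda^a u(X+\lambda Z)\quad (Z\in\R^{1+n}).
\]
The Lorentz transforms of the ODE solution $\kappa(-t)^{-a}$ are
\[
U_d(t,x)=\kappa\,(1-|d|^2)^{a/2}\,(d\cdot x-t)^{-a},\qquad d\in\R^n,\ |d|<1.
\]
Our main result says that there is no other way to blow up.

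\begin{Theorem}\label{main}
Let $n\ge1$, let $p$ satisfy \eqref{p},
and let $(u_0,u_1)\in H^1_{\loc}\times L^2_{\loc}$.
Assume that $T\not\equiv\infty$. Then
\[
T\in C^1(\R^n)\qquad\text{and}\qquad|\nabla T(x)|<1\quad\text{for all }x\in\R^n.
\]
Moreover, for every compact set $\cK\subset\R^n$
there exist $\gamma,\lambda_0,C>0$ with the following properties.
\begin{enumerate}
\item[(i)] $\nabla T$ is H\"older continuous of exponent $\gamma$ on $\cK$.
\item[(ii)] If $x_0\in\cK$, $X=(T(x_0),x_0)$ and $0<\lambda\le\lambda_0$,
then $h=u_{X,\lambda}-U_{\nabla T(x_0)}$ satisfies
\[
\|(h,h_t)(-1,\cdot)\|_{H^1\times L^2(|x|<1)}\le C\lambda^\gamma.
\]
\item[(iii)] Let $n=1$, or let $n=2,3$ and $(u_0,u_1)\in H^2_{\loc}\times H^1_{\loc}$.
If $x\in\cK$ and $0<T(x)-t\le\lambda_0$, then
\[
\Big|(T(x)-t)^{a}u(t,x)-\kappa\big(1-|\nabla T(x)|^2\big)^{a/2}\Big|
\le C(T(x)-t)^\gamma.
\]
\end{enumerate}
\end{Theorem}

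The second result shows that every blow-up is stable.

\begin{Theorem}\label{stab}
Under the assumptions of Theorem \ref{main},
let a sequence of data converge to $(u_0,u_1)$ in $H^1_{\loc}\times L^2_{\loc}$.
Then the corresponding functions $T_k$ are finite for large $k$,
and $T_k\to T$ in $C^1_{\loc}(\R^n)$.
\end{Theorem}

For data of finite energy we deduce the exact rate at the end of the lifespan.

\begin{Corollary}\label{cor}
Assume \eqref{p} and $(u_0,u_1)\in H^1\times L^2$.
Then $T_0=\inf T$, and $T_0\in(0,\infty]$ depends continuously on the data.
If $T_0<\infty$, then $\Sigma=\{x\,;\,T(x)=T_0\}$ is nonempty and compact,
and the following hold as $t\uparrow T_0$.
\begin{enumerate}
\item[(i)] $(T_0-t)^a u(t,x_0+(T_0-t)\,\cdot\,)\to\kappa$ in $H^1(|x|<1)$
for every $x_0\in\Sigma$.
\item[(ii)] $(T_0-t)^a u(t)\to\kappa\one_\Sigma$ in $L^2(\R^n)$.
\item[(iii)] $(T_0-t)^a\|u(t)\|_{L^\infty}\to\kappa$,
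provided that $n=1$, or $n=2,3$ and $(u_0,u_1)\in H^2\times H^1$.
\end{enumerate}
\end{Corollary}

\begin{Remark}
These results apply to the small solutions whose blow-up
was proved in the works quoted above.
The damping has a strong effect on their lifespan,
but none on the rate or on the constant $\kappa$.
By Corollary \ref{cor} (ii), an average $\int u\phi\,dx$ with $0\le\phi\in L^2$
grows like $(T_0-t)^{-a}$, as suggested by \eqref{fiw},
if and only if $\int_\Sigma\phi\,dx>0$.
\end{Remark}

\begin{Remark}
By \cite{MZ12,MZ18}, Theorem \ref{main} is false for the nonlinearity $|u|^{p-1}u$.
Some upper bound on $p$ is also needed.
For $n\ge5$, $p=3$ and $b\equiv0$, the solution
$\sqrt{8(n-1)(n-4)}\,(1-t)/((n-4)(1-t)^2+3|x|^2)$
of Glogi\'c and Sch\"orkhuber \cite{GlSc}
is positive for $t<1$ and has a different profile.
We do not claim that the bound in \eqref{p} is optimal,
and our proof does not cover $p=1+4/(n-1)$.
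\end{Remark}

Table 1 compares Theorem \ref{main} with the closest earlier results.
\begin{table}[!h]
\renewcommand{\arraystretch}{1.3}\small
\begin{tabular}{|c|c|c|c|}\hline
 & $n$ & assumption & conclusion\\ \hline
\cite{CF86} & $\le3$ & special data & $\Gamma$ is $C^1$ and spacelike\\ \hline
\cite{MZ07,MZ08,MZ12} & $1$ & $u\ge0$ & the same, with profile $U_d$\\ \hline
\cite{MZ03,MZ05,HaZa} & all & non-characteristic point & order of the rate\\ \hline
\cite{MZ15,MZ16} & all & the same, and profile $U_d$ & $\Gamma$ is $C^1$ nearby\\ \hline
Theorem \ref{main} & all & none on the data & $C^1$, spacelike, profile $U_d$\\ \hline
\end{tabular}
\caption{Results on the blow-up surface}
\end{table}

Let us describe the proof.
We foliate the backward cone of a point by hyperboloids,
as Tataru \cite{Ta} did with the forward cone.
This turns \eqref{eq} into a damped Klein--Gordon equation on the hyperbolic space,
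whose damping is positive exactly under \eqref{p}.
Since $|u|^p\ge0$, the nonzero stationary solutions are positive,
and they turn out to be the functions $U_d$.
Thus the elliptic maximum principle takes the place
of the positivity of the fundamental solution.

The main difficulty is that the solution might split into several solitons
which move apart. This is what happens at the characteristic points of \cite{MZ12}.
Solitons of one sign attract each other.
This fact is used in \cite{MZ12}, and in Euclidean space
in \cite{CDE} for the heat equation
and in \cite{CMYZ,CoDu} for the damped Klein--Gordon equation.
We express it as a one-sided {\L}ojasiewicz inequality
which holds at every energy level (Proposition \ref{loj}).
Together with the modified energy of Haraux and Jendoubi \cite{HaJe},
it gives exponential convergence to zero or to a single soliton.
The a priori bound comes from the concavity method \cite{Le}, arranged as in \cite{CMY}.
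The term $b(t)u_t$ does not decay in the new variables near the light cone,
and we control it by an additional weighted energy.
None of these steps requires the point to be non-characteristic,
and the estimates are uniform with respect to the vertex of the cone.
This uniformity and a variant of the touching cone argument of \cite{MZ08,MZ15}
yield the geometry of $\Gamma$.

Section 2 treats the stationary problem, and Section 3 the evolution
in the scaling variables. The main results are proved in Section 4.
The appendix contains the local theory.

We close the introduction with some notation.
We write $F(s)=|s|^ps/(p+1)$ and $\|\cdot\|_r$ for the $L^r$ norm.
The letters $C,c$ stand for positive constants.
Let $q=2n/(n-1)$ if $n\ge2$ and $q=p+1$ if $n=1$.
Let $M$ be $\R^n$ or the hyperbolic space, and let $I$ be an interval of length one.
The Sobolev embedding of $H^1(I\times M)$ into $L^{p+1}$ and $L^{2q-2}$,
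and integration of the time derivatives of $f^2$ and $|f|^q$, give
\begin{align}\label{trace}
\big\|\sup_I|f|\big\|_{L^2(M)}+\big\|\sup_I|f|\big\|_{L^q(M)}
+\|f\|_{L^{p+1}(I\times M)}\le C\|f\|_{H^1(I\times M)}.
\end{align}
Define $s$ by $(p-1)/q+2/s=1$.
By \eqref{p}, we have $2<s<\infty$, and $s<2n/(n-2)$ if $n\ge3$.
Hence, on $M$ and for every $\varepsilon>0$,
\begin{align}\label{hol}
\int|f|^{p-1}|gh|\le\|f\|_q^{p-1}\|g\|_s\|h\|_s,\qquad
\|g\|_s^2\le\varepsilon\|\nabla g\|_2^2+C_\varepsilon\|g\|_2^2.
\end{align}

\section{Stationary solutions and estimates of the energy on the hyperbolic space}
\subsection{Scaling variables}
Let $\HH=\{z=(z_0,z')\in\R^{1+n}\,;\,z_0=(1+|z'|^2)^{1/2}\}$
be the hyperbolic space, with metric $\mathsf g$,
volume $dV=dz'/z_0$ and origin $o=(1,0)$.
We have $\cosh\dist(z,\zeta)=z_0\zeta_0-z'\cdot\zeta'$.
Every point of the cone $\cC=\{|x|<-t\}$ is uniquely written as
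$(t,x)=-\tau z$ with $z\in\HH$ and $\tau=e^{-\sigma}$.
Since $\Box=\partial_\tau^2+n\tau^{-1}\partial_\tau-\tau^{-2}\Delta_\HH$, we obtain
\begin{align}\label{box}
\Box(\tau^{-a}v)=\tau^{-a-2}(v_{\sigma\sigma}+2\alpha v_\sigma+Av),\qquad
dt\,dx=\tau^{n+1}d\sigma\,dV,
\end{align}
where
\[
\alpha=a-\frac{n-1}2,\qquad A=-\Delta_\HH+m,\qquad
m=a(a+1-n)=\alpha^2-\frac{(n-1)^2}4.
\]
Condition \eqref{p} means that $\alpha>0$.
We also note that $ap=a+2$ and $a(p+1)-n-1=2\alpha$.
As $-\Delta_\HH\ge(n-1)^2/4$, the formula $\|v\|_H^2=\langle Av,v\rangle$
defines an equivalent norm on $H=H^1(\HH)$.
The dual norm is denoted by $\|\cdot\|_*$. We put
\[
S(v)=\frac12\|v\|_H^2-\int_\HH F(v)\,dV,\qquad S'(v)=Av-|v|^p.
\]
The functional $S$ is $C^2$, and $S''$ is bounded
and uniformly continuous on bounded subsets of $H$.
For $\zeta\in\HH$, let
\[
Q_\zeta=\kappa\,(\cosh\dist(\cdot,\zeta))^{-a}\in H,\qquad Q=Q_o.
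\]
Then $\tau^{-a}Q_\zeta(z)=U_d(-\tau z)$ with $d=\zeta'/\zeta_0$.
Therefore $S'(Q_\zeta)=0$ and $S(Q_\zeta)=S(Q)>0$.

\subsection{Classification and nondegeneracy}
We use the following symmetry theorem of Mancini and Sandeep
\cite[Section 2]{MaSa} (see also \cite{ADG}).
\emph{If $n\ge2$, $\lambda<(n-1)^2/4$ and $p>1$ is Sobolev subcritical,
then every positive solution $W\in H^1(\HH)$ of $-\Delta_\HH W-\lambda W=W^p$
is radial about some point.}
Uniqueness is also proved in \cite{MaSa},
but for $n=2$ under a restriction on $\lambda$ which excludes part of \eqref{p}.
We therefore use an identity modeled on that of Obata \cite{Ob}.

\begin{Lemma}\label{class}
The critical points of $S$ are $0$ and $Q_\zeta$, $\zeta\in\HH$.
\end{Lemma}

\begin{proof}
Let $AW=|W|^p$ and $W\ne0$. Testing with $\min(W,0)$ gives $W\ge0$.
By elliptic regularity and the strong maximum principle, $W$ is smooth and positive.
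If $n=1$, the claim follows from the first integral of $W''=a^2W-W^p$.
Let $n\ge2$. After an isometry, $W$ depends only on $r=\dist(z,o)$, and
\[
W''+(n-1)W'-mW=-(n-1)(\coth r-1)W'-W^{p-1}W.
\]
A radial function in $H$ is $O(e^{-(n-1)r/2})$,
so the coefficients on the right decay exponentially.
The characteristic roots on the left are $-a$ and $a+1-n>-(n-1)/2$.
By Levinson's theorem, $e^{ar}(W,W')\to c\,(1,-a)$ with $c>0$.
The right-hand side is then $O(e^{-(a+2)r})$, and variation of constants gives
$W^{(j)}=c(-a)^je^{-ar}(1+O(e^{-2r}))$ for $j=0,1,2$.
Thus $h=W^{-1/a}$ satisfies
\begin{align}\label{has}
h^{(j)}=c^{-1/a}e^r+O(e^{-r})\qquad(j=0,1,2).
\end{align}

Put $N=2a+2>n+1$, $B=\nabla^2h-h\,\mathsf g$ and $\Theta=B-N^{-1}(\tr B)\,\mathsf g$.
The equation for $W$ becomes
\begin{align}\label{heq}
h\tr B=(a+1)(|\nabla h|^2-h^2)+a^{-1}.
\end{align}
Differentiating, we get $h\nabla\tr B=N\Theta\nabla h$.
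Since $\mathrm{Ric}=-(n-1)\mathsf g$, we also have $\dv B=\nabla\tr B$.
Hence $\dv\Theta=(N-1)h^{-1}\Theta\nabla h$, that is, $\dv(h^{1-N}\Theta)=0$.
Let $\xi=z_0\nabla h-h\nabla z_0$.
As $\nabla^2z_0=z_0\mathsf g$, the symmetric part of $\nabla\xi$ is $z_0B$. Therefore
\[
\dv(h^{1-N}\Theta\xi)=z_0h^{1-N}\Big(|B|^2-\frac{(\tr B)^2}N\Big)
\ge\Big(1-\frac nN\Big)z_0h^{1-N}|B|^2.
\]
The eigenvalues of $B$ are $h''-h$ and $h'\coth r-h$.
By \eqref{has}, $|\Theta|=O(e^{-r})$ and $|\xi|=O(1)$.
The flux of $h^{1-N}\Theta\xi$ through the sphere of radius $r$
is thus $O(e^{(n-1-N)r})$, which tends to zero.
It follows that $B=0$ and $h=h(0)\cosh r$.
Finally, \eqref{heq} gives $h(0)^{-2}=a(a+1)$, so $W=Q$.
\end{proof}

General nondegeneracy results are due to Ganguly and Sandeep \cite{GaSa}.
In our case there is a direct proof.

\begin{Lemma}\label{ker}
The kernel of $A-pQ^{p-1}$ in $H$ is spanned by $z_0^{-a-1}z_i$, $1\le i\le n$.
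In other words, it is the tangent space of $\{Q_\zeta\}$ at $Q$.
\end{Lemma}

\begin{proof}
We have $pQ^{p-1}=(a+1)(a+2)z_0^{-2}$.
Let $y=z'/z_0$, which ranges over the unit ball,
and let $\pi$ be a homogeneous polynomial of degree $j$.
Applying \eqref{box} to $(-t)^{-a-j}\pi(-x)$, we find
\[
A\big(z_0^{-a}\pi(y)\big)=z_0^{-a-2}\big((a+j)(a+j+1)\pi-\Delta\pi\big)(y).
\]
This action is triangular with respect to the degree.
So the space of all $z_0^{-a}\pi(y)$, with $\pi$ a polynomial,
has a basis of solutions of $A\psi=(a+j)(a+j+1)z_0^{-2}\psi$, $j\ge0$.
Those with $j=1$ are the functions in the statement.
This space is contained in $H$.
It is dense in $L^2(z_0^{-2}dV)$,
because $z_0^{-2a-2}dV$ is a finite measure on $\{|y|<1\}$.
By the symmetry of $A$, an element of the kernel is orthogonal in $L^2(z_0^{-2}dV)$
to all basis elements with $j\neq1$. The lemma follows.
\end{proof}

\subsection{A one-sided {\L}ojasiewicz inequality}
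The next lemma expresses the attraction between solitons.

\begin{Lemma}\label{inter}
Fix $K\ge2$. Let $R=\sum_{i=1}^KQ_{\zeta^i}$ and $l=\min_{i\ne j}\dist(\zeta^i,\zeta^j)$.
As $l\to\infty$, we have
\[
\|S'(R)\|_*^2=o(e^{-al}),\qquad S(R)\le KS(Q)-ce^{-al}.
\]
\end{Lemma}

\begin{proof}
Write $Q_i=Q_{\zeta^i}$, $\mu=\min(2,(p+1)/2)>1$ and $G=\sum_{i\ne j}(Q_iQ_j)^\mu$.
Let $l_{ij}=\dist(\zeta^i,\zeta^j)$.
We use Fermi coordinates about the geodesic through $\zeta^i$ and $\zeta^j$,
with arclength $y$ and distance $r$ from the geodesic. In these coordinates
\[
Q_iQ_j=\kappa^2(\cosh r)^{-2a}\big(\cosh y\cosh(y-l_{ij})\big)^{-a},\quad
dV=\cosh r\,(\sinh r)^{n-2}dr\,dy\,d\omega.
\]
(For $n=1$ only $y$ is present.) Since $2a\mu>n-1$, we obtain
$\int G\le C(1+l)e^{-a\mu l}=o(e^{-al})$.

Consider a point at which, say, $Q_1$ is the largest of the $Q_i$. There we have
$0\le R^p-\sum Q_i^p\le CQ_1^{p-1}\sum_{i\ne1}Q_i$, and
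$(Q_1^{p-1}Q_i)^2\le C(Q_1Q_i)^{\min(p,2)}\le CG$ for $i\ne1$.
As $S'(R)=\sum Q_i^p-R^p$, this proves the first claim.
At the same point, convexity gives
$R^{p+1}\ge Q_1^{p+1}+(p+1)Q_1^p\sum_{j\ne1}Q_j$.
Moreover, $Q_i^pQ_j\le(Q_iQ_1)^{(p+1)/2}\le CG$ for $i\ne1$ and all $j$.
Hence, everywhere,
\[
R^{p+1}\ge\sum_iQ_i^{p+1}+(p+1)\sum_{i\ne j}Q_i^pQ_j-CG.
\]
Put $I=\sum_{i\ne j}\int Q_i^pQ_j$.
Since $\|R\|_H^2=K\|Q\|_H^2+I$, we get
$S(R)\le KS(Q)-\frac12I+C\int G$.
Integration over the unit balls about the $\zeta^i$ shows that $I\ge ce^{-al}$.
\end{proof}

The following decomposition is of a standard type (cf.\ \cite{BhSa}).

\begin{Lemma}\label{ps}
Assume that $S(v_k)\to\ell$ and $\|S'(v_k)\|_*\to0$.
Then, along a subsequence, there exist $K\ge0$ and points $\zeta_k^1,\dots,\zeta_k^K$,
whose mutual distances tend to infinity, such that
$\|v_k-\sum_iQ_{\zeta_k^i}\|_H\to0$. Moreover, $\ell=KS(Q)$.
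\end{Lemma}

\begin{proof}
The identity $(p+1)S(v)-\langle S'(v),v\rangle=\frac{p-1}2\|v\|_H^2$
shows that $(v_k)$ is bounded.
Suppose that we have found $j\ge0$ sequences of isometries $g_k^i$ such that
$v_k\circ g_k^i\rightharpoonup Q$ and the points $\zeta_k^i=g_k^i(o)$ move apart.
Put $R_k=\sum_{i\le j}Q_{\zeta_k^i}$ and $h_k=v_k-R_k$.
Then $h_k\circ g_k^i\rightharpoonup0$ and
\begin{align}\label{pyt}
\|v_k\|_H^2=j\|Q\|_H^2+\|h_k\|_H^2+o(1).
\end{align}
A covering of $\HH$ by unit balls with bounded overlap gives
\[
\|h\|_{p+1}^{p+1}\le C\|h\|_H^2\sup_z\|h\|_{L^{p+1}(B(z,1))}^{p-1}.
\]
If $\|h_k\|_{p+1}\not\to0$, then by Rellich's theorem there are isometries $g_k$
with $h_k\circ g_k\rightharpoonup W\ne0$ along a subsequence.
The point $g_k(o)$ must move away from every $\zeta_k^i$.
Thus $v_k\circ g_k\rightharpoonup W$ and $S'(W)=0$.
By Lemma \ref{class}, we may take $W=Q$ after composing with a fixed isometry,
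and we have increased $j$ by one.
By \eqref{pyt}, the process stops at some $j=K$, with $\|h_k\|_{p+1}\to0$. Then
$Ah_k=S'(v_k)-S'(R_k)+|v_k|^p-R_k^p$ tends to zero in the dual of $H$,
by Lemma \ref{inter}. Finally, $\ell=\lim S(R_k)=KS(Q)$.
\end{proof}

\begin{Proposition}\label{loj}
For every $\ell\in\R$ there exists $\eta>0$ such that
\[
\eta\,(S(v)-\ell)\le\|S'(v)\|_*^2\qquad
\text{for all $v\in H$ with }S(v)\le\ell+\eta.
\]
\end{Proposition}

\begin{proof}
Otherwise there are $v_k$ with
\begin{align}\label{neg}
k\|S'(v_k)\|_*^2<S(v_k)-\ell\le1/k.
\end{align}
By Lemma \ref{ps}, $\ell=KS(Q)$ and $v_k=R_k+h_k$
with $R_k=\sum_iQ_{\zeta_k^i}$ and $h_k\to0$.
We replace the centers by ones which minimize $\|h_k\|_H$
over the closed unit balls about the original centers.
The old and the new $R_k$ differ by $o(1)$, so the centers move by $o(1)$.
The minimum is therefore interior, and $h_k$ is orthogonal in $H$
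to the tangent space of $\{Q_\zeta\}$ at each $Q_{\zeta_k^i}$.

We claim that $\|h_k\|_H\le C\|S''(R_k)h_k\|_*$ for large $k$.
If not, then $\hat h_k=h_k/\|h_k\|_H$ satisfies
$\|(A-pR_k^{p-1})\hat h_k\|_*\to0$ along a subsequence.
Let $g_k^i$ be an isometry with $g_k^i(o)=\zeta_k^i$.
Every weak limit of $\hat h_k\circ g_k^i$ belongs to the kernel in Lemma \ref{ker}
and is orthogonal to it, so it is zero.
Hence $\int R_k^{p-1}\hat h_k^2\le C\sum_i\int Q_{\zeta_k^i}^{p-1}\hat h_k^2\to0$.
This gives $\|\hat h_k\|_H^2=p\int R_k^{p-1}\hat h_k^2+o(1)\to0$, which is absurd.

Since $S'(v_k)=S'(R_k)+S''(R_k)h_k+o(\|h_k\|_H)$, the claim yields
$\|h_k\|_H\le C\|S'(v_k)\|_*+C\|S'(R_k)\|_*$. By Taylor's formula,
\[
S(v_k)\le S(R_k)+C\|S'(R_k)\|_*^2+C\|S'(v_k)\|_*^2.
\]
For large $k$, the sum of the first two terms on the right is at most $KS(Q)=\ell$.
This is trivial if $K\le1$, and it follows from Lemma \ref{inter} if $K\ge2$.
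We have contradicted \eqref{neg}.
\end{proof}

\section{Energy estimates and convergence in the scaling variables}
\subsection{Localization}\label{loc}
We call $Y\in\Gamma$ \emph{minimal} if $\overline{\cC(Y)}\cap\Gamma=\{Y\}$.
It will turn out that all points of $\Gamma$ are minimal.
Fix a minimal point $Y$, and let $\nu=\nu(n,p)\in(0,1)$
be a small constant, to be chosen in Section \ref{apr}.
We replace $u$ by $u_{Y,\lambda}$ with a small $\lambda$,
which replaces $b$ by $\lambda b(t_Y+\lambda\,\cdot)$.
Thus we may assume that $Y=0$, that the initial time is less than $-2$,
and that $|b|\le\nu$ on $[-2,2]$.
By minimality, there is $r_0\in(0,1/4)$ such that
\[
\Omega=\{-1\le t\le-1/2,\ |x|\le|t|+r_0\}\subset D.
\]
This is the only use of minimality in this section.
Let $\cN=\{X\in\overline D\,;\,|t_X|+|x_X|\le r_0\}$.
Take a smooth function $\chi(t)$ with values in $[0,1]$,
such that $\chi=0$ for $t\le-1$ and $\chi=1$ for $t\ge-1/2$.
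For $X\in\cN$ we use the coordinates $(t,x)=X-\tau z$, $\tau=e^{-\sigma}$, and put
\[
w=\tau^au,\qquad v=v_X=\chi w,\qquad\Pi_\sigma=(\sigma,\sigma+1)\times\HH.
\]
The aim of this section is the following result.

\begin{Proposition}\label{conv}
\begin{enumerate}
\item[(i)] $\|v_X\|_{H^1(\Pi_\sigma)}\le C$ for all $X\in\cN$ and $\sigma\in\R$.
\item[(ii)] For every $X\in\cN$ there is $W_X\in\{0\}\cup\{Q_\zeta\,;\,\zeta\in\HH\}$
such that $\|v_X-W_X\|_{H^1(\Pi_\sigma)}\to0$ as $\sigma\to\infty$.
\item[(iii)] For all $X\in\cN$ in a neighborhood of $0$, we have $S(W_X)\le S(W_0)$.
There are $C,\gamma>0$ such that, for all these $X$ for which equality holds,
\begin{align}\label{unif}
\|v_X-W_X\|_{H^1(\Pi_\sigma)}\le Ce^{-\gamma\sigma}\qquad(\sigma\ge0).
\end{align}
\end{enumerate}
\end{Proposition}

Let $\theta=t_X-t=e^{-\sigma}z_0$.
Then $\theta_\sigma=-\theta$, $|\nabla\theta|\le\theta$ and
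$\tau^2\partial_t=\theta\partial_\sigma+\nabla\theta\cdot\nabla$,
where $\nabla$ is now the gradient on $\HH$.
On the support of $\chi$ we have $\theta\le2$. In particular $v=0$ for $\sigma\le-1$.
The part of this support on which $\sigma$ is bounded
corresponds to a compact subset of $D$.
So $v$ is defined for all $\sigma$,
and on each slab $\Pi_\sigma$ it is an $H^1$ function with bounded support.
By \eqref{box},
\begin{align}
&v_{\sigma\sigma}+2\alpha v_\sigma+Av=\chi|w|^p+g,\label{veq}\\
&g=-b\,\big(\theta(v_\sigma+av)+\nabla\theta\cdot\nabla v\big)+g_0,\qquad
g_0=\tau^{a+2}\big(2\chi'u_t+(\chi''+b\chi')u\big).\notag
\end{align}
The errors caused by the cut-off are measured by
$\rho(\sigma)=\|g_0\|_2^2+\|\one_\Omega w\|_{p+1}^{p+1}$.
For $\sigma\ge-1$ we have
\begin{align}\label{rho}
\int_\sigma^\infty\rho\le Ce^{-2\alpha\sigma},\qquad
\|\one_\Omega w(\sigma)\|_q\le Ce^{-\alpha\sigma}.
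\end{align}
Indeed, by \eqref{box} the integral is at most
$Ce^{-2\alpha\sigma}\iint_\Omega(u_t^2+u^2+|u|^{p+1})\,dt\,dx$.
For the second bound, note that $dV=\tau^{1-n}\theta^{-1}dx$ on each hyperboloid
and that $\theta\ge1/4$ on $\Omega$. Hence
$\|\one_\Omega w\|_q\le C\tau^{a-(n-1)/q}\|\sup_t\one_\Omega|u|\|_{L^q(\R^n)}$,
and we use \eqref{trace} and $q\ge2$.

The constants in \eqref{rho}, and those in the lemmas below, are independent of $X$.
They depend on $u$ only through a bound for its $H^1$ norm
on a fixed compact neighborhood of $\Omega$ in $D$.

\subsection{A priori estimate}\label{apr}
Let $\mathsf e=\frac12(v_\sigma^2+|\nabla v|^2+mv^2)-\chi^2F(w)$.
For $\mu\in\{0,\nu\}$ we define
\begin{align*}
E_\mu&=\int_\HH\theta^\mu\mathsf e,&
P_\mu&=\int_\HH\theta^\mu\Big(vv_\sigma+\Big(\alpha-\frac\mu2\Big)v^2\Big),\\
K_\mu&=\int_\HH\theta^\mu v_\sigma^2,&
N_\mu&=\int_\HH\theta^\mu(v_\sigma^2+|\nabla v|^2+v^2).
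\end{align*}
Note that $N_\nu\le2N_0$.
The next proof shows that $E_\mu$ and $P_\mu$ have locally integrable derivatives.
We use their absolutely continuous representatives,
and pointwise inequalities are understood for almost every $\sigma$.
Put $k_0=(p+7)/4$, so that $2<k_0<p+1$.

\begin{Lemma}\label{diff}
There are $c_0,C_0>0$, depending only on $n$ and $p$,
such that for small $\nu$ and for $\mu\in\{0,\nu\}$,
\begin{align}
E_\mu'&\le-\mu E_\mu-(2\alpha-\nu^{1/2})K_\mu+C_0\nu^{3/2}N_\nu+C_\nu\rho,\label{dE}\\
P_\mu'&\ge-(p+1)E_\mu+k_0K_\mu+c_0N_\mu-C_\nu\rho.\label{dP}
\end{align}
\end{Lemma}

\begin{proof}
By Proposition A (iii), we may multiply \eqref{veq} by $v_\sigma$. This gives
\[
\mathsf e_\sigma=\dv(v_\sigma\nabla v)-2\alpha v_\sigma^2+gv_\sigma
+(p-1)\chi\chi_\sigma F(w),
\]
where $|\chi_\sigma|=\theta|\chi'|\le C\one_\Omega$.
Since $|b|\le\nu$ and $\theta\le2$ on the support of $v$,
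we have $\int\theta^\mu g^2\le C\nu^2N_\nu+C\rho$.
Integration against $\theta^\mu$ therefore yields
\[
E_\mu'\le-\mu E_\mu-2\alpha K_\mu+CK_\mu^{1/2}(\nu N_\nu^{1/2}+\rho^{1/2})+C\rho,
\]
and \eqref{dE} follows from Young's inequality.

Next we multiply \eqref{veq} by $\theta^\mu v$ and use $v\chi|w|^p=(p+1)\chi^2F(w)$.
Every term containing a derivative of $\theta^\mu$ or the factor $\mu$
is $O(\nu N_\mu)$. Thus
\[
P_\mu'=-(p+1)E_\mu+\frac{p+3}2K_\mu+\frac{p-1}2\int\theta^\mu(|\nabla v|^2+mv^2)
+O(\nu N_\mu+\nu^{-1}\rho).
\]
Moreover,
\begin{align}\label{coer}
\int\theta^\mu(|\nabla v|^2+mv^2)=\|\theta^{\mu/2}v\|_H^2+O(\nu N_\mu)
\ge c\,(N_\mu-K_\mu)-C\nu N_\mu.
\end{align}
As $(p+3)/2>k_0$, we obtain \eqref{dP}.
\end{proof}

We now introduce
\[
\cE=E_0+E_\nu-\frac\nu{p+1}P_\nu.
\]
In the derivative of $\cE$ the terms $\nu E_\nu$ from \eqref{dE} and \eqref{dP} cancel.
Hence, for small $\nu$,
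\begin{align}\label{lyap}
\cE'\le-(2\alpha-\nu^{1/2})(K_0+K_\nu)-\frac{c_0\nu}{2(p+1)}N_\nu+C_\nu\rho.
\end{align}

\begin{Lemma}\label{bdd}
If $\nu=\nu(n,p)$ is sufficiently small, then $N_0(\sigma)\le C$ for almost every $\sigma$.
\end{Lemma}

\begin{proof}
Let $\bv=(v,\theta^{\nu/2}v)\in L^2\times L^2$. Then
$P:=P_0+P_\nu=\langle\bv,\bv'\rangle+\alpha\|\bv\|^2$ and
\[
\|\bv'\|^2\le(1+\nu^{1/2})(K_0+K_\nu)+\nu^{3/2}N_\nu.
\]
Since $k_0<p+1$, \eqref{lyap} implies
$(p+1)\cE'\le-2\alpha k_0\|\bv'\|^2+C\rho$ for small $\nu$.
We integrate this from $\sigma=-1$
and insert the result into the sum of the two inequalities \eqref{dP}.
The term $\nu P_\nu$ and the error made in replacing $K_0+K_\nu$ by $\|\bv'\|^2$
are at most $C(n,p)\nu^{1/2}N_0$. So, for small $\nu$,
\[
P'\ge k_0\Psi+\frac{c_0}2N_0-C_1-C_1\rho,\qquad
\Psi:=\|\bv'\|^2+2\alpha\int_{-1}^\sigma\|\bv'\|^2.
\]
Put $\widetilde P=P-C_1\int_\sigma^\infty\rho$. As $|P|\le CN_0$, we have
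\begin{align}\label{Pt}
\widetilde P'\ge k_0\Psi+\frac{c_0}2N_0-C_1\ge k_0\Psi+c_2|\widetilde P|-C_2.
\end{align}

Suppose that $c_2\widetilde P(\sigma_1)>C_2$ for some $\sigma_1 \ge -1$.
By \eqref{Pt}, this inequality persists for $\sigma\ge\sigma_1$,
and $\widetilde P'\ge k_0\Psi$ there. The function
\[
\Phi=\frac12\|\bv\|^2+\alpha\int_{-1}^\sigma\|\bv\|^2
+C_1\int_\sigma^\infty\!\!\int_{\sigma'}^\infty\rho
\]
satisfies $\Phi'=\widetilde P\in(0,P]$ for $\sigma\ge\sigma_1$.
Since $\bv(-1)=0$, we have
$P=\langle\bv,\bv'\rangle+2\alpha\int_{-1}^\sigma\langle\bv,\bv'\rangle$.
The Schwarz inequality gives
$(\Phi')^2\le P^2\le2\Phi\Psi\le(2/k_0)\Phi\Phi''$.
Thus $\Phi^{1-k_0/2}$ is positive, concave and strictly decreasing
on $[\sigma_1,\infty)$, which is impossible.
Hence $\widetilde P\le C_2/c_2$.
Also, $\widetilde P$ increases whenever $\widetilde P<-C_2/c_2$,
so $|\widetilde P|\le C$.
Integrating the first inequality in \eqref{Pt}, we get $\int_\sigma^{\sigma+1}N_0\le C$.

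By \eqref{trace}, it follows that $\|v(\sigma)\|_2+\|v(\sigma)\|_q\le C$.
On the support of $\chi$ we have $|w|\le|v|+\one_\Omega|w|$.
So \eqref{hol} and \eqref{rho} give
\[
\int\chi^2|w|^{p+1}=\int|w|^{p-1}v^2\le\varepsilon N_0+C_\varepsilon.
\]
Together with \eqref{coer}, this shows that $\cE\ge cN_0-C$ if $\nu(n,p)$ is small.
On the other hand, $\cE\le C$ by \eqref{lyap} and \eqref{rho}.
\end{proof}

We fix $\nu$ from now on. Lemma \ref{bdd} proves Proposition \ref{conv} (i).

\subsection{Convergence and the proof of Proposition \ref{conv}}
Let
\[
\cD=K_0+N_\nu+\|S'(v)\|_*^2,\qquad\gamma_0=\alpha\min(2,p-1).
\]

\begin{Lemma}\label{strict}
There is a bounded, locally absolutely continuous function $\cL$ on $[0,\infty)$ such that
\begin{align}\label{L}
\cL'\le-c\,\cD,\qquad|\cL-S(v)|\le C_*(\cD+e^{-\gamma_0\sigma}).
\end{align}
\end{Lemma}

\begin{proof}
We write \eqref{veq} as $v_{\sigma\sigma}=-S'(v)-2\alpha v_\sigma+\tilde g$,
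where $\tilde g=g+\chi|w|^p-|v|^p$.
Since $|\chi|w|^p-|v|^p|\le\one_\Omega|w|^{p-1}|v|$,
it follows from \eqref{hol}, \eqref{rho} and Lemma \ref{bdd} that
$\|\tilde g\|_*^2\le C(N_\nu+\rho+e^{-\gamma_0\sigma})$.
We also have
\begin{align}\label{h2}
\||v|^{p-1}\psi\|_2\le C\|v\|_H^{p-1}\|\psi\|_{H^2}.
\end{align}
For $n\le2$ this follows from $H\subset L^{2p}$.
For $n\ge3$ it follows from $H\subset L^{2n/(n-2)}$ and the Sobolev embedding of $H^2$,
because $(p-1)\frac{n-2}{2n}<\min(\frac2n,\frac12)$.

Let $J=\langle S'(v),A^{-1}v_\sigma\rangle$. Then
\[
J'=K_0-p\int|v|^{p-1}(\operatorname{sgn}v)\,v_\sigma\,A^{-1}v_\sigma
+\langle S'(v),A^{-1}v_{\sigma\sigma}\rangle.
\]
To justify this, mollify $A^{-1}v_\sigma$ in $\sigma$ and pass to the limit, using
$A^{-1}v_\sigma\in L^\infty H^2$, $A^{-1}v_{\sigma\sigma}\in L^2_{\loc}H$ and \eqref{h2}.
Consequently,
\[
J'\le-\tfrac12\|S'(v)\|_*^2+C(K_0+N_\nu+\rho+e^{-\gamma_0\sigma}).
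\]
By \eqref{lyap}, if $\varepsilon$ is small and $C$ is large, then
\[
\cL=\cE+\varepsilon J+C\int_\sigma^\infty(\rho(\sigma')+e^{-\gamma_0\sigma'})\,d\sigma'
\]
satisfies the first inequality in \eqref{L}.
Using \eqref{hol} and \eqref{rho} again, we have
\begin{align*}
|E_0-S(v)|&\le K_0+\int\one_\Omega|w|^{p-1}v^2\le K_0+Ce^{-\gamma_0\sigma},\\
|E_\nu|+|P_\nu|&\le CN_\nu+\int|w|^{p-1}(\theta^{\nu/2}v)^2\le CN_\nu,
\end{align*}
and $|J|\le C\cD$. This proves the second inequality.
By Lemma \ref{bdd}, $\cL$ is bounded.
\end{proof}

\begin{proof}[Proof of Proposition \ref{conv} (ii) and (iii)]
The function $\cL$ decreases to a limit $\ell$.
Take $\eta$ from Proposition \ref{loj}, and let $\sigma_1\ge0$ satisfy
\begin{align}\label{enter}
\cL(\sigma_1)\le\ell+\eta/2.
\end{align}
For $\sigma\ge\sigma_1$ we claim that $\cL-\ell\le C(\cD+e^{-\gamma_0\sigma})$.
If $S(v)\le\ell+\eta$, this follows from Proposition \ref{loj} and \eqref{L}.
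Otherwise $\cL-\ell\le\eta/2\le S(v)-\cL$, and it follows from \eqref{L} alone.
Thus $(\cL-\ell)'\le-c(\cL-\ell)+Ce^{-\gamma_0\sigma}$. Hence, for some $\gamma>0$,
\[
c\int_\sigma^\infty\cD\le\cL(\sigma)-\ell\le Ce^{-2\gamma(\sigma-\sigma_1)}
\qquad(\sigma\ge\sigma_1).
\]
Since $\|v_\sigma\|_2^2\le\cD$, the function $v$ converges exponentially in $L^2$
to some $W=W_X$. By Lemma \ref{bdd} and interpolation,
it converges weakly in $H$ and exponentially in $L^{p+1}$.
As $S'(v)\to0$ along a sequence, we have $S'(W)=0$, and then
$\|v-W\|_H\le\|S'(v)\|_*+C\|v-W\|_{p+1}$.
With a smaller $\gamma$, we conclude that
\begin{align}\label{exp}
\|v-W\|_{H^1(\Pi_\sigma)}\le Ce^{-\gamma(\sigma-\sigma_1)}\qquad(\sigma\ge\sigma_1).
\end{align}
Lemma \ref{class} now gives (ii), and \eqref{L} gives $\ell=S(W)\in\{0,S(Q)\}$.
Only two levels occur, so we may use one $\eta<S(Q)$ for all $X$.
Then $C$ and $\gamma$ in \eqref{exp} are independent of $X$.

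It remains to choose $\sigma_1$ uniformly. Put
\[
\Lambda_X(\sigma)=\int_\sigma^{\sigma+1}\big(S(v_X)+C_*\cD\big)\,d\sigma'
+C_*e^{-\gamma_0\sigma}.
\]
By \eqref{L}, we have $S(W_X)\le\cL(\sigma+1)\le\Lambda_X(\sigma)$,
and $\Lambda_X(\sigma)\to S(W_X)$ as $\sigma\to\infty$.
Fix $\sigma_0$ with $\Lambda_0(\sigma_0)<S(W_0)+\eta/2$.
Since translations are continuous in $H^1_{\loc}(D)$,
we have $v_X\to v_0$ in $H^1(\Pi_{\sigma_0})$ as $X\to0$.
The maps $S$ and $S'$ are Lipschitz on bounded sets,
so $\Lambda_X(\sigma_0)<S(W_0)+\eta/2$ for $X$ near $0$.
For these $X$ we get $S(W_X)\le S(W_0)$.
If equality holds, then \eqref{enter} holds with $\sigma_1=\sigma_0+1$,
and \eqref{unif} follows from \eqref{exp} and (i).
\end{proof}

\section{Proofs of Theorems \ref{main}, \ref{stab} and Corollary \ref{cor}}
\subsection{The profile at every point of the blow-up surface}
On a compact subset of $\cC$ and for small $\lambda$, we have
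$u_{X,\lambda}(-\tau z)=\tau^{-a}v_X(\sigma-\log\lambda,z)$.
So Proposition \ref{conv} (ii) says that, as $\lambda\to0$,
$u_{X,\lambda}$ converges in $H^1_{\loc}(\cC)$ either to $0$ or to some $U_d$.
This limit does not depend on the normalization of Section \ref{loc}.
Under \eqref{unif}, the error is $O(\lambda^\gamma)$
on each compact subset of $\cC$, uniformly in $X$.
We may assume that $\gamma\le\min(1,a)$.
Let $B_0\subset\R^{1+n}$ be the ball with center $(-1,0)$ and radius $1/2$.
Its closure lies in $\cC$.

\begin{Lemma}\label{nonzero}
If $Y\in\Gamma$ is minimal, then $u_{Y,\lambda}\to U_d$ in $H^1_{\loc}(\cC)$
for some $|d|<1$.
\end{Lemma}

\begin{proof}
Normalize $Y=0$ and suppose that $W_0=0$.
By Proposition \ref{conv} (iii), there is a small $r_1>0$ such that
\begin{align}\label{small}
\|u_{X,\lambda}\|_{H^1(B_0)}\to0\quad(\lambda\to0)
\quad\text{uniformly for }X\in\overline D,\ |X|\le2r_1.
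\end{align}
By minimality, $T(x)>-r_1$ for $|x|=r_1$.
So there is $\delta\in(1/2,1)$ with $T(x)+\delta|x|>0=T(0)$ on this sphere.
Hence $T(x)+\delta|x|$ attains its minimum over $\{|x|\le r_1\}$ at an interior point $y$,
and $T(x)\ge T(y)-\delta|x-y|$ near $y$. Put $Y'=(T(y),y)$.

Take $R\in(1,1/\delta)$. The compact set
$\cK=[-\frac{1+R}2,-1]\times\{|x|\le R\}$ lies in the cone $\{\delta|x|<-t\}$.
For a small $\varepsilon>0$, it is covered by finitely many balls
$Z_j+\varepsilon B_0$ with $Z_j$ in this cone.
For small $\lambda$ we have $Y'+\lambda Z_j\in D$ and
\[
u_{Y',\lambda}(Z_j+\varepsilon Z)
=\varepsilon^{-a}u_{Y'+\lambda Z_j,\,\varepsilon\lambda}(Z).
\]
Thus \eqref{small} gives $u_{Y',\lambda}\to0$ in $H^1(\cK)$.
By Fubini's theorem, there are times $t_\lambda\in[-\frac{1+R}2,-1]$ at which
the Cauchy data of $u_{Y',\lambda}$ tend to zero in $H^1\times L^2(|x|<R)$.
We extend these data to $\R^n$ and apply Proposition A (ii).
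For small $\lambda$, this continues $u_{Y',\lambda}$
to the cone with vertex $(t_\lambda+R,0)$.
Since $t_\lambda+R>0$, we obtain $Y'\in D$, a contradiction.
\end{proof}

\begin{Lemma}\label{allmin}
Every point of $\Gamma$ is minimal.
\end{Lemma}

\begin{proof}
Let $X\in\Gamma$, and let $Y$ be a point of the compact set
$\overline{\cC(X)}\cap\Gamma$ with the least time coordinate. Then $Y$ is minimal.
Suppose that $Y\ne X$. Since $\cC(X)\subset D$,
the segment from $Y$ to $X$ is null, and it lies in $\overline D$.
After the normalization $Y=0$, this segment contains a point
$X'=\varepsilon(1,\omega)\in\cN$ with $\varepsilon>0$ and $|\omega|=1$.
In the coordinates with vertex $X'$ we have
\[
\tau^2=2\varepsilon(\omega\cdot x-t)+t^2-|x|^2.
\]
Therefore $c\lambda\le\tau^2\le C\lambda$ on $\lambda B_0$ for small $\lambda$.
In particular, $\lambda B_0$ is covered by a bounded number of slabs $\Pi_\sigma$.
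By Proposition \ref{conv} (i), \eqref{trace} and \eqref{box},
\[
C\ge\iint_{\lambda B_0}|v_{X'}|^{p+1}d\sigma\,dV
=\iint_{\lambda B_0}\tau^{2\alpha}|u|^{p+1}dt\,dx
\ge c\lambda^\alpha\iint_{\lambda B_0}|u|^{p+1}dt\,dx.
\]
On the other hand, Lemma \ref{nonzero} gives
\begin{align}\label{big}
\iint_{\lambda B_0}|u|^{p+1}dt\,dx
=\lambda^{-2\alpha}\iint_{B_0}|u_{0,\lambda}|^{p+1}dt\,dx\ge c\lambda^{-2\alpha}.
\end{align}
These estimates are incompatible as $\lambda\to0$. Hence $X=Y$.
\end{proof}

\subsection{Regularity of the blow-up surface and blow-up rates}
\begin{proof}[Proof of Theorem \ref{main}]
By compactness it suffices to work near one point of $\Gamma$.
By Lemma \ref{allmin}, we may normalize this point as in Section \ref{loc}.
Lemmas \ref{nonzero} and \ref{allmin} show that
$W_X=Q_{\zeta(X)}$ for all $X\in\Gamma\cap\cN$.
Thus \eqref{unif} holds for all $X\in\Gamma$ near $0$.
Fix $\sigma$ so large that its right-hand side is less than $\frac12\|Q\|_2$.
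Since $v_X$ vanishes on $\Pi_\sigma\cap\{z_0>2e^{\sigma+1}\}$,
the points $\zeta(X)$ remain in a compact set.
Hence there is $d_0<1$ such that, for $X\in\Gamma$ near $0$,
every compact $\cK\subset\cC$ and small $\lambda$,
\begin{align}\label{rate}
\|u_{X,\lambda}-U_{d(X)}\|_{H^1(\cK)}\le C_\cK\lambda^\gamma,\qquad|d(X)|\le d_0.
\end{align}

\emph{Step 1: regularity of $T$.}
Let $X=(T(x),x)$ and $X'=(T(x'),x')$ be distinct points near $0$,
and put $d=d(X)$, $d'=d(X')$.
Write $X'=X+\lambda Z'$ with $|Z'|=1/10$, so that $\lambda\le C|x-x'|$.
We have $u_{X,\lambda}(Z)=u_{X',\lambda}(Z-Z')$,
and $B_0-Z'$ lies in a fixed compact subset of $\cC$. By \eqref{rate},
\[
\|U_d-U_{d'}(\cdot-Z')\|_{L^2(B_0)}\le C\lambda^\gamma.
\]
Both functions are bounded above and below on $B_0$ by positive constants.
So the same estimate holds for their powers of order $-1/a$,
which are affine functions. Comparing coefficients, we find
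\begin{align}\label{c1}
|d-d'|\le C|x-x'|^\gamma,\qquad
|T(x')-T(x)-d\cdot(x'-x)|\le C|x-x'|^{1+\gamma}.
\end{align}
Thus $T$ is $C^1$, $\nabla T(x)=d(X)$ and $|\nabla T|\le d_0<1$ near $0$.
This also proves (i).

\emph{Step 2: proof of (ii).}
We first extend \eqref{rate} to compact subsets of $\{d_0|x|<-t\}$.
Let $(t_1,x_1)$ belong to this cone,
and let $X'=X+\lambda Z'$ be the point of $\Gamma$ above $x_X+\lambda x_1$.
By \eqref{c1}, $Z'=(d\cdot x_1+O(\lambda^\gamma),x_1)$ and $d'=d+O(\lambda^\gamma)$.
Take a small ball about $(t_1,x_1)$, independent of $X$ and $\lambda$.
Its translate by $-Z'$ lies in a fixed compact subset of $\cC$. In $H^1$ of this ball,
\[
u_{X,\lambda}=u_{X',\lambda}(\cdot-Z')
=U_{d'}(\cdot-Z')+O(\lambda^\gamma)=U_d+O(\lambda^\gamma).
\]
A finite covering gives the extension. In particular, \eqref{rate} holds
on a compact neighborhood $\cK$ of $\{-1\}\times\{|x|\le1\}$.

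Write $\tilde u=u_{X,\lambda}$, $U=U_d$ and $h=\tilde u-U$. Then
$\Box h=|\tilde u|^p-U^p-\lambda b(t_X+\lambda t)\tilde u_t$, and
$(|\tilde u|^p-U^p)h_t=\partial_tG_1-U_tG_2$, where
\[
G_1=F(\tilde u)-F(U)-U^ph,\qquad G_2=|\tilde u|^p-U^p-pU^{p-1}h.
\]
On $\cK$ we have $|G_1|+|G_2|\le C(h^2+|h|^{p+1})$.
Let $\varphi$ be a cut-off function supported in the interior of $\cK$
and equal to one on $\{-1\}\times\{|x|\le1\}$.
We multiply the equation by $\varphi^2h_t$, as allowed by Proposition A (iii),
and integrate over $t<-1$. By \eqref{rate} and \eqref{trace}, we obtain at $t=-1$
\[
\int\varphi^2|\nabla_{t,x}h|^2dx
\le C\int\varphi^2(h^2+|h|^{p+1})\,dx+C\lambda^{2\gamma}.
\]
By \eqref{trace}, the $L^2$ and $L^q$ norms of $h(-1)$
on the support of $\varphi$ are $O(\lambda^\gamma)$. By \eqref{hol},
$\int\varphi^2|h|^{p+1}\le C\lambda^{\gamma(p-1)}\|\varphi h\|_{H^1}^2$,
and the gradient part of this term is absorbed for small $\lambda$. This proves (ii).

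\emph{Step 3: proof of (iii).}
For $n=1$ we use $H^1\subset L^\infty$. Let $n=2,3$.
Since $p<3$ when $n=3$, on the unit ball we have
\begin{align}\label{prod}
\||f|^{p-1}g\|_2\le\|f\|_{H^1}^{p-1}(\varepsilon\|\nabla g\|_2+C_\varepsilon\|g\|_2).
\end{align}
We apply the linear energy inequality in cones to spatial difference quotients of $u$.
With \eqref{prod} and Gronwall's inequality, it shows that
$(u,u_t)$ is bounded in $H^2\times H^1$ on compact subsets of $D$.
Now let $\lambda=\lambda(t)=T(x_0)-t$ and
$\mathsf n(t)=\|\nabla_{t,x}\nabla_xu(t)\|_{L^2(|x-x_0|<\lambda)}$,
and put $j=a+2-n/2>1$. By (ii) and the rescaled form of \eqref{prod},
\[
\||u|^{p-1}\nabla_xu\|_{L^2(|x-x_0|<\lambda)}
\le\varepsilon\lambda^{-1}\mathsf n+C_\varepsilon\lambda^{-j-1}.
\]
Hence, for small $\lambda(t_1)$ and $t_1<t_2<T(x_0)$, the energy inequality gives
\[
\mathsf n(t_2)\le\mathsf n(t_1)
+\int_{t_1}^{t_2}(\lambda^{-1}\mathsf n+C\lambda^{-j-1})\,dt.
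\]
As $j>1$, Gronwall's inequality yields $\mathsf n\le C\lambda^{-j}$,
locally uniformly in $x_0$. So $h(-1)$ is bounded in $H^2(|x|<1)$.
The inequality $\|h\|_\infty\le C\|h\|_2^{1-n/4}\|h\|_{H^2}^{n/4}$
gives $|h(-1,0)|\le C\lambda^{\gamma/4}$.
This is (iii), after renaming $\gamma$.
\end{proof}

\subsection{Stability and the lifespan}
\begin{proof}[Proof of Theorem \ref{stab}]
Normalize an arbitrary point of $\Gamma$ as in Section \ref{loc},
and apply the same change of variables to the solutions $u_k$, defined on $D_k$.
By Proposition A (iv), we have $\liminf T_k(0)\ge0$,
and $u_k\to u$ in $H^1$ near $\Omega$.
So, for large $k$, the lemmas of Section 3 apply to $u_k$ with uniform constants.

Suppose that $T_k(0)\ge\varepsilon$ along a subsequence, where $0<\varepsilon\le r_0$.
Lemma \ref{bdd} with vertex $(\varepsilon,0)$ bounds $u_k$ in $L^{p+1}$
on a fixed neighborhood of the origin.
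Letting $k\to\infty$, we get $\|u\|_{L^{p+1}(\lambda B_0)}\le C$ for all small $\lambda$.
This contradicts \eqref{big}. Thus $T_k\to T$ pointwise,
and the convergence is locally uniform because the $T_k$ are $1$-Lipschitz.

Let $x_k\to0$, and let $v_k$ be the function $v$
associated with $u_k$ and the vertex $(T_k(x_k),x_k)$.
By Proposition A (iv), $v_k\to v_0$ in $H^1(\Pi_\sigma)$ for every $\sigma$.
By Theorem \ref{main}, the limit of $v_k$ as $\sigma\to\infty$
is the soliton $Q_{\zeta_k}$ which corresponds to $d=\nabla T_k(x_k)$.
The last paragraph of the proof of Proposition \ref{conv} applies without change,
and it gives \eqref{unif} for $v_k$, uniformly for large $k$.
Therefore $Q_{\zeta_k}\to W_0$ in $H$, that is, $\nabla T_k(x_k)\to\nabla T(0)$.
Since the point and the sequence were arbitrary,
$\nabla T_k\to\nabla T$ locally uniformly.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
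Fix $M\ge1$. For $j\in\mathbb Z^n$, multiply the data by the translate
of a fixed cut-off function, equal to one on $\{|x-j|\le M+n\}$.
The norms $R_j$ of the resulting data are square summable.
For large $|j|$, Proposition A (i) and (ii) show that $T\ge M$ on $\{|x-j|<n\}$,
and that the $H^1\times L^2$ norm of $(u,u_t)(t)$ on this ball
is at most $CR_j$ for $t<M$.
Hence $T(x)\to\infty$ as $|x|\to\infty$, uniformly for data in a compact set,
and $(u,u_t)\in C([0,\inf T);H^1\times L^2)$.
This gives $T_0\ge\inf T$, and the opposite inequality is clear.
The continuity of $T_0$ follows from Theorem \ref{stab} if $T_0<\infty$,
and from Proposition A (iv) if $T_0=\infty$.

Let $T_0<\infty$. Then $\Sigma$ is nonempty and compact, and $\nabla T=0$ on $\Sigma$.
So (i) follows from Theorem \ref{main} (ii).
Let $\cK$ be a small compact neighborhood of $\Sigma$.
Outside $\cK$, the function $u(t)$ remains bounded in $L^2$ as $t\uparrow T_0$.
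Under the assumptions of (iii) it also remains bounded in $L^\infty$ there,
by the local $H^1$ bounds if $n=1$ and by the local $H^2$ bounds of Step 3 if $n=2,3$.
Thus (iii) follows from Theorem \ref{main} (iii).

To prove (ii), put $V(t,x)=\kappa(1-|\nabla T(x)|^2)^{a/2}(T(x)-t)^{-a}$.
Let $x_0\in\cK$ and $\lambda=T(x_0)-t\ge T_0-t$.
By Theorem \ref{main} (i) and (ii), the mean of $|u-V|^2$ over $\{|x-x_0|<\lambda/2\}$
is at most $C\lambda^{2\gamma-2a}\le C(T_0-t)^{2\gamma-2a}$.
The Besicovitch covering theorem gives
$\|(u-V)(t)\|_{L^2(\cK)}\le C(T_0-t)^{\gamma-a}$.
Finally, $(T_0-t)^aV\to\kappa\one_\Sigma$ pointwise and boundedly on $\cK$.
\end{proof}

\section*{Appendix}
We collect the local theory used above.
The arguments are classical (cf.\ \cite{GiVe}),
and we include them because of the damping term.

\begin{PropA}
Assume \eqref{p}.
\begin{enumerate}
\item[(i)] Two solutions on $\cC(X)$ with the same data coincide.
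\item[(ii)] Let $M\ge1$ and $|b|\le M$ on $[0,M]$.
Compactly supported data of norm at most $R$ in $H^1\times L^2$ give a solution
in $C([0,t_1];H^1)\cap C^1([0,t_1];L^2)$, where $t_1=t_1(R,M)>0$.
If $R$ is small in terms of $M$, one can take $t_1=M$,
and the norm of the solution is at most $C(M)R$.
\item[(iii)] Let $Z$ be a smooth vector field and $\psi$ a smooth function.
Every solution satisfies, in the sense of distributions, the divergence identity
obtained by multiplying the equation by $Zu+\psi u$ and writing $|u|^pZu=ZF(u)$.
\item[(iv)] Let the data of $u_k$ converge to those of $u$
in $H^1_{\loc}\times L^2_{\loc}$.
Then each compact subset of $D$ lies in the domain $D_k$ of $u_k$ for large $k$,
and $u_k\to u$ in $H^1_{\loc}(D)$.
\end{enumerate}
\end{PropA}

\begin{proof}
(i) Let $\bar q=2(n+1)/(n-1)$,
and let $E$ be the forward fundamental solution of $\Box$.
The inequality of Strichartz \cite{St} states that
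$\|E*G\|_{\bar q}\le C\|G\|_{\bar q'}$ on $\R^{1+n}$.
For $n=1$ it is trivial, with $\bar q=\infty$.
Let $h$ be the difference of two solutions, multiplied by $\exp(\frac12\int_0^tb)$.
On any smaller cone $\cC'$ we have $h\in L^{\bar q}$ and $\Box h=Vh$,
where $V\in L^{(n+1)/2}$ by \eqref{p}.
Thus $h=E*(\one_{\cC'}Vh)$ on $\cC'$.
We divide $\cC'$ into finitely many time slabs on which $V$ is small.
H\"older's inequality then gives $h=0$ on these slabs successively.
Only the boundedness of the solutions in $H^1\times L^2$ was used.

(ii) Replace $|u|^p$ by the Lipschitz function $f_k(u)=\min(|u|^p,k|u|)$,
and let $F_k(s)=\int_0^sf_k$. The modified problem has a global solution $u^k$,
whose energy $e_k=\int(\frac12|\nabla_{t,x}u^k|^2-F_k(u^k))\,dx$
satisfies $e_k'=-b\|u^k_t\|_2^2$.
Let $\mathsf n(t)=\sup_{[0,t]}\|(u^k,u^k_t)\|_{H^1\times L^2}$. Then
\[
\|u^k(t)\|_2\le R+t\,\mathsf n,\qquad\|u^k(t)\|_q^q\le CR^q+Ct\,\mathsf n^q.
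\]
As long as $t(1+\mathsf n)^q\le1$, the energy identity and \eqref{hol}
give $\mathsf n\le C(R,M)$.
By continuity, this bound holds on an interval $[0,t_1]$ independent of $k$.
For small $R$ we use instead $\mathsf n^2\le C(M)(R^2+\mathsf n^{p+1})$ on $[0,M]$,
which follows from the energy identity and Gronwall's inequality.

A subsequence converges in $C([0,t_1];L^{p+1})$,
and weakly in $H^1\times L^2$ at each time, to a bounded weak solution $u$.
Let $e$ be its energy, and let $M'=2M+1$. We have
\[
\exp(-M't)e_k(t)+\int_0^t\exp(-M't')\big(M'e_k+b\|u^k_t\|_2^2\big)\,dt'=e_k(0).
\]
The left-hand side is positive definite in the derivatives of $u^k$,
and the potential terms converge.
So the same relation holds for $u$ with the sign $\le$.
By (i), we can restart the construction at any time, in either direction.
This shows that $e$ is Lipschitz and $e'=-b\|u_t\|_2^2$.
Hence the relation for $u$ is an equality.
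It follows that $u^k\to u$ strongly in $H^1((0,t_1)\times\R^n)$,
and in $H^1\times L^2$ at each time.
The continuity of $e$ and the weak continuity of $(u,u_t)$
give strong continuity in time.

(iii) By (i), every solution coincides locally with one constructed in (ii).
The identity holds for $u^k$, with $f_k$ and $F_k$, because $\Box u^k\in L^2$.
It passes to the limit by the strong convergence just proved.

(iv) Consider convergent data supported in a fixed ball.
The corresponding solutions from (ii) satisfy the energy identity.
So the compactness argument in (ii) shows that they converge strongly
in $H^1((0,t_1)\times\R^n)$, and in $H^1\times L^2$ at each time.
Now let $X\in D$, and take $X'\in D$ slightly above $X$.
For $t\le t_X$, the Cauchy data of $u$ are bounded on the sections of $\cC(X')$.
These sections are balls which admit uniformly bounded extension operators.
Applying the preceding statement and (i) on finitely many time intervals,
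we obtain (iv) on $\cC(X)$.
Finitely many such cones cover any compact subset of $D$.
\end{proof}

\end{document}
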